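\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{intro_heat}{Theorem \ref{heat_thm}}
\newtheorem*{intro_grace}{Theorem \ref{grace_thm}}
\newtheorem*{intro_newman}{Theorem \ref{newman_thm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
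\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cpc}{cap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Symb}{Symb}

\title{Grace's Theorem for Lorentz Cones and the\\ Lieb-Sokal Theorem for Vector Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 1981, Lieb and Sokal showed that ferromagnetic heat flows preserve stability on products of half-planes. Their theorem, like Grace's theorem and the Borcea-Br{\"a}nd{\'e}n characterization, is tied to products of circular regions. We characterize the stability-preserving heat flows on the tube over an arbitrary proper convex cone: everything is decided by quadratic polynomials, even when one restricts to functions which are already known to remain stable under some other flows. For Lorentz cones this leads to a scale of stability notions indexed by $p \geq 1$, and to a Grace's theorem which pairs $p$-stable with $q$-stable functions whenever $1/p+1/q \geq 1$. The self-dual case $p=2$ yields a symbol characterization of linear operators, and it extends the general Lee-Yang theorems of Newman and of Lieb and Sokal to spins with any number of components. In particular, rotation-invariant single-spin measures satisfy the Lee-Yang theorem for all ferromagnetic interactions if and only if they satisfy it on a single site.
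\end{abstract}

\section{Introduction}

In 1974, Newman \cite{newman} showed that the Lee-Yang theorem \cite{leeyang} for one-component ferromagnets holds for an even single-spin measure as soon as it holds for one spin. Lieb and Sokal \cite{liebsokal} traced this to a fact about differential operators: if $Q$ has nonnegative entries, then the \emph{heat flow} $e^{Q(\partial)} = \exp(\sum Q_{ab}\partial_a\partial_b)$ preserves stability on a product of right half-planes. This is an unbounded degree form of Grace's theorem \cite{grace}. Borcea and Br{\"a}nd{\'e}n \cite{bb1,bb2} later placed it inside their characterization of all stability preservers, and Leake \cite{leake} showed that the bounded degree characterization follows from Grace's theorem and the $\mathrm{SL}_2(\C)$-invariance of the apolarity form.

All of these results concern products of circular regions. The natural next regions are the tubes $T_K := \{z \in \C^n : \re z \in K^\circ\}$ over convex cones $K \subset \R^n$. A polynomial is \emph{$K$-stable} if it has no zeros in $T_K$, and Definition \ref{stable_def} extends this to the space $\cE$ of entire functions of order less than two. The most important example is the Lorentz cone $L_N := \{(x_1,x_\perp) \in \R^N : x_1 \geq |x_\perp|\}$, whose tube is the Lee-Yang region for spins with $N$ components. For $N \leq 2$ this tube is a product of half-planes. For $N \geq 3$ it is irreducible, and $\mathrm{SO}(2,N)$ takes the place of $\mathrm{SL}_2(\R)$. Two problems arise, the first from J{\"o}rgens and Theobald \cite{jt} and the second from \cite{liebsokal}.

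\begin{problem}
Extend Grace's theorem and the theory of stability preservers to $K$-stability.
\end{problem}

\begin{problem}
Extend the theorems of Newman and of Lieb and Sokal to spins with $N \geq 3$ components.
\end{problem}

Toward Problem 1, Codenotti, Gardoll, and Theobald \cite{cgt} proved a conic Lieb-Sokal lemma for one directional derivative. Toward Problem 2, Lieb and Sokal treated couplings with $J^1 \geq \sum_{\alpha \geq 2}|J^\alpha|$. This excludes isotropic interactions, and the natural ferromagnetic condition is $J^1 \geq \max_{\alpha \geq 2} |J^\alpha|$. The latter is known to suffice for the unit sphere in $\R^3$, by passing to the limit from quantum spins (see the survey \cite{fr}). Kozitsky \cite{kozitsky} studies chains for even $N$, and the case of the unit sphere with $N \geq 4$ is Conjecture 9.2.27 of \cite{simon}.

We first solve Problem 1 for heat flows, for every cone and in a relative form. Given a convex cone $\cA \ni 0$ of real symmetric matrices, call $F \in \cE$ \emph{$\cA$-stable} if $e^{P(\partial)}F$ is $K$-stable for all $P \in \cA$. Call a real symmetric matrix $S$ \emph{$K$-Lorentzian} if it is nonnegative on $K \times K$ and has at most one positive eigenvalue.

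\begin{intro_heat}
Fix a proper convex cone $K$, a convex cone $\cA$ as above, and a real symmetric matrix $Q$. Then $e^{tQ(\partial)}$ preserves $\cA$-stability for all $t \geq 0$ if and only if $\tr(QS) \geq 0$ for every $K$-Lorentzian $S$ which satisfies $\tr(PS) \geq 0$ for all $P \in \cA$.
\end{intro_heat}

One consequence is negative: the Lieb-Sokal theorem carries over verbatim only to simplicial cones (Corollary \ref{simplicial_cor}). For Lorentz cones, the freedom in $\cA$ repairs this. Let $[z,w] := z_1w_1 - z_\perp \cdot w_\perp$, and let $\Box := [\partial,\partial]$ be the wave operator. We say that $F$ is \emph{$p$-stable} if
\[
\exp\big(t(p\,\partial_u^2 - \Box)\big)F \quad \text{is $L_N$-stable for all $t \geq 0$ and all $u \in L_N$ with $[u,u]=1$.}
\]
This condition weakens as $p$ grows, and $p = N$ gives ordinary stability. Let $\langle f,g \rangle$ denote the Lorentz-invariant apolarity form, which is the value of $e^{[\partial_z,\partial_w]}f(z)g(w)$ at the origin. We state our Grace's theorem here for one cone, and prove it for products.

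\begin{intro_grace}
Fix $p,q \geq 1$ with $1/p + 1/q \geq 1$. If $f$ is $p$-stable and $g$ is $q$-stable, then $\langle f(z+\cdot), g(w+\cdot) \rangle \neq 0$ for all $z,w \in T_{L_N}$.
\end{intro_grace}

The exponent $p=2$ is self-dual. It coincides with ordinary stability when $N \leq 2$, which explains why the classical theory stops at two components. It also gives the answer to Problem 2.

\begin{intro_newman}
Let $\mu_1,\ldots,\mu_m$ be rotation-invariant real measures on $\R^N$, with $\int e^{|\sigma|^r} d|\mu_j| < \infty$ for some $r>2$. The Lee-Yang theorem holds for these single-spin measures and all ferromagnetic interactions if and only if
\[
\int \exp\big(h \cdot \sigma + b(\sigma_1^2 - |\sigma_\perp|^2)\big)\, d\mu_j(\sigma) \neq 0
\]
for all $j$, all $b \geq 0$, and all $h \in \C^N$ with $\re h_1 > |\im h_\perp|$.
\end{intro_newman}

Here ferromagnetic interactions may include on-site terms, so that the displayed condition is itself a one-site case of the Lee-Yang theorem. We point out three further features of our results.

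\begin{enumerate}
\item \emph{The measure need not be a product.} Any measure which has the Lee-Yang property under on-site ferromagnetic terms has it under all ferromagnetic interactions. On a product of spheres the on-site terms cost nothing, and we characterize all continuous Boltzmann factors which preserve the Lee-Yang property (Theorem \ref{ls_thm} and Corollary \ref{asano_cor}).
\item \emph{There is a symbol characterization.} An operator maps the natural class of $2$-stable functions to non-vanishing functions exactly when its symbol is $2$-stable (Theorem \ref{symbol_thm}).
\item \emph{The conditions on flows are sharp.} The inequality $1/p+1/q \geq 1$ cannot be relaxed in Theorem \ref{flow_thm}. If only ordinary stability is assumed, the anisotropic condition of Lieb and Sokal is necessary (Example \ref{sharp_ex}).
\end{enumerate}

We do not characterize all preservers of ordinary $L_N$-stability. We also do not know whether, for \emph{positive} measures, the case $b=0$ of the condition in Theorem \ref{newman_thm} implies the rest. For signed measures it does not (Remark \ref{final_rem}).

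\subsubsection*{The Main Idea}

Proofs of Grace's theorem usually lower the degree with polar derivatives. We use a maximum principle instead. Suppose that $|F|$ has a positive minimum on the closed tube. At that point $\xi := \nabla \log F$ is real and lies in the dual cone, and
\[
S := \re(\nabla^2 F/F) = \xi\xi^T - H
\]
for some positive semidefinite $H$. So $S$ has at most one positive eigenvalue, and $e^{tQ(\partial)}$ changes $\log|F|$ at the rate $\tr(QS)$. If we minimize over the flows in $\cA$ as well, we gain the inequalities $\tr(PS) \geq 0$. The condition in Theorem \ref{heat_thm} then says that the minimum cannot decrease.

The difficulty is that zeros might enter from infinity. To prevent this we bend the boundary of the tube inward, and we cancel the resulting error by allowing small \emph{complex} heat flows. A preliminary regularization makes those flows harmless. After that, Grace's theorem reduces to an inequality for traces of Lorentzian forms.

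\subsubsection*{A Roadmap}

In \S\ref{prelim_sect}, we fix notation. In \S\ref{stab_sect}, we prove the estimates on stable functions that the maximum principle requires. In \S\ref{heat_sect}, we characterize the stability-preserving heat flows. In \S\ref{grace_sect}, we specialize to Lorentz cones and prove Grace's theorem and the symbol characterization. In \S\ref{spin_sect}, we apply these results to vector spins.

\section{Preliminaries}\label{prelim_sect}

\subsection{Notation}

Throughout, $K \subset \R^n$ is a \emph{proper} convex cone: it is closed, it has nonempty interior $K^\circ$, and it contains no line. Its dual cone is $K^*$. The \emph{depth} of $z \in T_K$ is $d(z) := \dist(\re z, \partial K)$, so that $d(z) \leq |z|$. We fix $\ee \in K^\circ$ with $d(\ee) = 1$. Then $d(z + s\ee) \geq d(z) + s$ for $s \geq 0$, and $x + |x|\ee \in K$ for all $x \in \R^n$.

The dot product is always bilinear, and $\partial_u := u \cdot \nabla$. For symmetric matrices we write $S(u,v) := u^TSv$, $S(u) := S(u,u)$, and $Q:S := \tr(QS)$. The operator norm is denoted by $|Q|$. Constants $C$ may change from line to line.

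\subsection{Heat Flows}

Let $\cE$ be the space of entire functions on $\C^n$ which satisfy
\begin{equation}\label{growth}
|F(z)| \leq \exp\big(A(1+|z|)^\rho\big)
\end{equation}
for some $A$ and some $\rho \in [1,2)$. A complex symmetric matrix $Q$ can be written as $2Q = XX^T$ with $|X|^2 = 2|Q|$. If $\mathbf{g}$ is a standard Gaussian vector in $\R^n$, then
\[
e^{Q(\partial)}F(z) = \E\, F(z + X\mathbf{g}).
\]
These operators form a commutative group acting on $\cE$, and they depend holomorphically on $Q$. For $Q$ in a bounded set, the functions $e^{Q(\partial)}F$ obey a common bound (\ref{growth}). For $\psi \in \C^n$ we have
\begin{equation}\label{shift}
e^{Q(\partial)}\big[e^{\psi \cdot z}F(z)\big] = e^{\psi \cdot z + Q(\psi)}\,\big(e^{Q(\partial)}F\big)(z + 2Q\psi).
\end{equation}

\subsection{Lorentzian Forms}

The $K$-Lorentzian forms are the quadratic case of the Lorentzian polynomials of \cite{bh,bl}. We recall three elementary properties of a nonzero $K$-Lorentzian $S$. First, $S(u) > 0$ for $u \in K^\circ$. Second, if $S(u) > 0$ and $S(u,w) = 0$, then $S(w) \leq 0$. Third, we have the reverse Cauchy-Schwarz inequality $S(u,v) \geq \sqrt{S(u)S(v)}$ for $u,v \in K$.

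Since $S(x+iy) = S(x) - S(y) + 2iS(x,y)$, the first two properties show that $S(z)$ omits $(-\infty,0]$ on $T_K$. It takes every positive value there. So for real $c$,
\begin{equation}\label{quadratic}
S(z) + c \text{ has no zeros in } T_K \iff c \geq 0.
\end{equation}

\section{Stability Theory on Cones}\label{stab_sect}

\subsection{Stable Functions}

For entire functions, stability must exclude factors like $e^{-z}$ on the right half-plane. We build this in with an inequality of Hermite-Biehler type.

\begin{definition}\label{stable_def}
A function $F \in \cE$ is \emph{weakly $K$-stable} if
\begin{equation}\label{hb}
|F(z-u)| \leq |F(z+u)| \qquad \text{for all } z \in T_K,\ u \in K.
\end{equation}
It is \emph{$K$-stable}, or simply \emph{stable}, if also $F \not\equiv 0$.
\end{definition}

Weak stability passes to pointwise limits in $\cE$. A stable function has no zeros in $T_K$: if $F(w) = 0$, then $F(w-2u) = 0$ for all small $u \in K$, and so $F \equiv 0$. Lemma \ref{real_lemma} gives the converse in the cases of interest.

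\begin{lemma}\label{harnack_lemma}
Suppose $F$ satisfies (\ref{growth}), has no zeros in $T_K$, and satisfies $|F(s\ee)| \geq c > 0$ for $s \geq 1$. Then for $z \in T_K$, with $R := 1+|z|$ and $d := d(z)$,
\[
\big|\log|F(z)|\big| \leq CR^{\rho+1}/d \qquad \text{and} \qquad |\nabla \log F(z)| \leq CR^{\rho+1}/d^2,
\]
where $C$ depends only on $A$, $\rho$, $c$, $K$, and $\ee$.
\end{lemma}
\begin{proof}
We work in the intersection of $T_K$ with a ball whose radius is a large multiple of $R$. There $U := C'R^\rho - \log|F|$ is positive and pluriharmonic for a suitable $C'$, and $U(R\ee) \leq CR^\rho$. The segment from $R\ee$ to $z + R\ee$ has length at most $R$ and depth at least $R$, so Harnack's inequality gives $U(z+R\ee) \leq CR^\rho$. Harnack's inequality for $s \mapsto U(z+s\ee)$ on the disc $|s-R| < R + d/|\ee|$ then gives $U(z) \leq CR^{\rho+1}/d$. Finally, $|\nabla \log F(z)| = |\nabla U(z)| \leq CU(z)/d$ by the gradient estimate for positive harmonic functions.
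\end{proof}

\begin{lemma}\label{real_lemma}
Suppose $F \in \cE$ has no zeros in $T_K$. If $F$ is a polynomial, or if $F$ is real on $i\R^n$, then $F$ is stable.
\end{lemma}
\begin{proof}
For a polynomial, factor $s \mapsto F(z+su)$, which has no zeros with $\re s \geq 0$.

Now let $F$ be real on $i\R^n$, so that $F(-\bar z) = \overline{F(z)}$. Then $s \mapsto F(is\ee)$ is a real entire function of order less than two with only real zeros. Its Hadamard product shows that $|F(s\ee)|$ is nondecreasing for $s>0$, so Lemma \ref{harnack_lemma} applies. Fix $x+iy \in T_K$ and $u \in K^\circ$, and put
\[
\beta(s) := F(sx+iy-u)/F(sx+iy+u), \qquad \re s \geq 0.
\]
We have $|\beta| = 1$ on the imaginary axis. By Lemma \ref{harnack_lemma}, $\beta$ has finite order, and $\log|\beta(s)| = O(|s|^{\rho-1})$ as $s \to \infty$ in each sector $|\arg s| \leq \phi < \pi/2$. So for $\epsilon>0$, the function $\beta(s)e^{-\epsilon s}$ is bounded in that sector. For $\phi$ close to $\pi/2$, the Phragm{\'e}n-Lindel{\"o}f principle bounds it in the two remaining sectors. It is therefore bounded by $1$ in the half-plane. Thus $|\beta(1)| \leq 1$, and (\ref{hb}) follows by continuity in $u$.
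\end{proof}

The next lemma is a conic form of an argument of P{\'o}lya and de Bruijn (see \cite{debruijn}).

\begin{lemma}\label{shift_lemma}
Fix a stable $F$ and $u \in K$. Then $F(z+u) + aF(z-u)$ is stable for $|a|<1$ and weakly stable for $|a| = 1$. Further, $e^{\partial_u^2}F$ is stable.
\end{lemma}
\begin{proof}
Let $|a|<1$ and $G(z) := F(z+u)+aF(z-u)$. Fix $z \in T_K$ and $v \in K$, and put $g(s) := G(z+sv)$. For $\re s \geq 0$, we apply (\ref{hb}) in the directions $u$, $(\re s)v$, and $u+(\re s)v$ to get
\[
|g(s)| \geq (1-|a|)\,|F(z+u+sv)| > 0, \qquad |g(-\bar s)| \leq 2\,|F(z+u+sv)|.
\]
So $\overline{g(-\bar s)}/g(s)$ is bounded and holomorphic for $\re s \geq 0$, with modulus $1$ on the imaginary axis. Hence $|g(-1)| \leq |g(1)|$, and $G$ is stable. The case $|a|=1$ is a limit. By the central limit theorem, $e^{\partial_u^2}F$ is the limit of $\cosh(\sqrt{2/k}\,\partial_u)^kF$. (Sums of random signs are uniformly sub-Gaussian, which gives uniform integrability.) The limit is nonzero since heat flows are invertible.
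\end{proof}

\subsection{Regularization}

We need the logarithmic derivative to grow sublinearly at fixed depth. Averaging over a random series of shifts achieves this.

\begin{lemma}\label{reg_lemma}
Let $\cF$ be a family of stable functions with a common bound (\ref{growth}) and with $\inf_{F \in \cF}|F(\ee)| > 0$. Fix $\gamma$ with $1/2 < \gamma < 2/(\rho+2)$, and define
\[
\cR_\epsilon := \prod_{j \geq 1} \cosh(\epsilon j^{-\gamma}\partial_\ee).
\]
There is $\alpha \in (0,1)$ with the following property. For all small $\epsilon>0$ and all $\kappa > 0$, there is $C_0$ such that for each $F \in \cF$ the function $\cR_\epsilon F$ is stable and
\[
|\nabla \log \cR_\epsilon F(z)| \leq C_0(1+|z|)^\alpha \qquad \text{whenever } d(z) \geq \kappa/2.
\]
Also, $\cR_\epsilon$ commutes with heat flows, and $\cR_\epsilon F \to F$ locally uniformly as $\epsilon \to 0$.
\end{lemma}
\begin{proof}
Put $\lambda_j := \epsilon j^{-\gamma}$ and $G_k(z) := \E F(z + \sum_{j>k} \pm\lambda_j\ee)$ with independent random signs, so that $G_0 = \cR_\epsilon F$. These sums are sub-Gaussian with variance $O(\epsilon^2)$. Hence the $G_k$ obey a common bound (\ref{growth}), and $G_k \to F$ as $\epsilon \to 0$, uniformly in $k$, in $F$, and on compact sets. They are weakly stable by Lemma \ref{shift_lemma}. For small $\epsilon$ we thus have $|G_k(s\ee)| \geq |G_k(\ee)| \geq c > 0$ for $s \geq 1$. So all $G_k$ are stable, and Lemma \ref{harnack_lemma} applies to them with one constant.

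On $T_K$ we have $G_{j-1}(z) = \frac12 G_j(z+\lambda_j\ee)(1+\beta_j(z))$, where $|\beta_j| \leq 1$ by (\ref{hb}). The function $\log(1+\beta_j)$ has bounded imaginary part, so its gradient is at most $C/d(z)$. Let $Y_j := \lambda_1+\cdots+\lambda_j$, which is of order $j^{1-\gamma}$. Iterating gives
\[
|\nabla \log G_0(z)| \leq |\nabla \log G_k(z+Y_k\ee)| + \sum_{j=0}^{k-1} \frac{C}{d(z)+Y_j}.
\]
By the choice of $\gamma$, there is $\nu$ with $\nu\gamma<1$ and $2\nu(1-\gamma) > \rho$. Take $k := \lceil R^\nu \rceil$ with $R := 1+|z|$. Then $Y_k$ is of order $R^{\nu(1-\gamma)} \leq R$. The first term above is $O(R^{\rho+1-2\nu(1-\gamma)})$ and the sum is $O(R^{\nu\gamma})$. Both exponents are less than $1$.
\end{proof}

\subsection{Complex Heat Flows}

We now show that no heat flow, real or complex, can create zeros deep inside the tube.

\begin{lemma}\label{deep_lemma}
There is $c>0$, depending only on $K$ and $\ee$, with the following property. Suppose $G$ is stable and $|\nabla \log G(z)| \leq \omega(z) := C_0(1+|z|)^\alpha$ for $d(z) \geq \kappa/2$, where $\alpha \in (0,1)$. Then for complex symmetric $Q$,
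\[
d(z) \geq \kappa \ \text{ and } \ |Q|\,\omega(z) \leq c\,d(z) \quad \Longrightarrow \quad e^{Q(\partial)}G(z) \neq 0.
\]
\end{lemma}
\begin{proof}
Write $d := d(z)$ and $\omega := \omega(z)$. On the ball of radius $d/2$ about $z$ we have $|\nabla \log G| \leq 2\omega$. For $c \leq 1/16$, Brouwer's theorem gives $z'$ with $|z'-z| \leq d/4$ and $z' = z + 2Q\psi$, where $\psi := \nabla \log G(z')$. Define
\[
\widetilde G(w) := e^{-\psi \cdot w}\,G(z'+w)/G(z').
\]
By (\ref{shift}), it suffices to show that $e^{Q(\partial)}\widetilde G(0) \neq 0$.

We claim that $|\widetilde G(w)| \leq e^{b|w|^2}$ for all $w \in \C^n$, with $b := C\omega/d$. For $|w| \leq d/8$ this follows from Cauchy's estimate, since $\log \widetilde G$ vanishes to second order at $0$. For $r := |w| \geq d/8$, (\ref{hb}) gives $|G(z'+w)| \leq |G(z'+w+2r\ee)|$. The segment from $z'$ to $z'+w+2r\ee$ has length at most $Cr$ and depth at least $d(z')$. On it we have $|\nabla \log G| \leq \omega\,(1+Cr/(1+|z|)) \leq C\omega r/d$. Integrating along the segment proves the claim.

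By Cauchy's estimate, the homogeneous part of $\widetilde G$ of degree $2k$ is at most $(eb/k)^k|w|^{2k}$. The odd parts have mean zero at $w = X\mathbf{g}$, and $\E|X\mathbf{g}|^{2k} \leq (Ck|Q|)^k$. Therefore $|e^{Q(\partial)}\widetilde G(0) - 1| \leq \sum_{k \geq 1}(Cb|Q|)^k$, which is less than $1$ for small $c$.
\end{proof}

\section{Stability Properties of Heat Flows}\label{heat_sect}

We now come to the characterization of stability-preserving flows. For the positive orthant and $\cA = \{0\}$, it reduces to the condition of Lieb and Sokal that $Q$ have nonnegative entries. (See \cite{wei} for general generators on products of circular regions.)

\begin{theorem}\label{heat_thm}
Fix a proper convex cone $K \subset \R^n$, a convex cone $\cA \ni 0$ of real symmetric matrices, and a real symmetric matrix $Q$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $e^{tQ(\partial)}$ preserves $\cA$-stability on $\cE$ for all $t \geq 0$.
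\item $e^{Q(\partial)}$ maps $\cA$-stable quadratic forms to stable polynomials.
\item $Q:S \geq 0$ for every $K$-Lorentzian $S$ such that $P:S \geq 0$ for all $P \in \cA$.
\end{enumerate}
\end{theorem}

By Lemma \ref{shift_lemma}, none of the three conditions changes if we replace $\cA$ by the closed convex cone generated by $\cA$ and the matrices $uu^T$ with $u \in K$. We assume that this has been done. Call $Q$ \emph{strict} if the inequality in $(iii)$ is strict for all the nonzero $S$ considered there. We first make strictness quantitative.

\begin{lemma}\label{control_lemma}
If $Q$ is strict, then there are $M,\delta>0$ with the following property. Let $S = \xi\xi^T - H$, where $H$ is positive semidefinite and $\xi \in \R^n$ satisfies $\dist(\xi,K^*) \leq \delta|\xi|$. Then $(Q-P_0):S \geq 0$ for some $P_0 \in \cA$ with $|P_0| \leq M$.
\end{lemma}
\begin{proof}
Such an $S$ is negative semidefinite on the orthogonal complement of a unit vector within distance $\delta$ of $K^*$. (If $\xi = 0$, any unit vector of $K^*$ will do.) Suppose the lemma fails for $M = 1/\delta = k$ for every $k$. Scale the counterexamples $S_k$ to norm $1$ and pass to a limit $S \neq 0$. Then $S \leq 0$ on $\xi^\perp$ for some unit vector $\xi \in K^*$. Since $Q:S_k < P:S_k$ for all $P \in \cA$ with $|P| \leq k$, we get $Q:S \leq 0$, and also $P:S \geq 0$ for all $P \in \cA$.

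In particular $S(u) \geq 0$ on $K$. Given $u,v \in K^\circ$, scale them so that $\xi \cdot u = \xi \cdot v$. Then $S(u-v) \leq 0$, and so $2S(u,v) \geq S(u)+S(v) \geq 0$. Thus $S$ is $K$-Lorentzian, which contradicts strictness.
\end{proof}

The next result is the maximum principle described in the introduction.

\begin{proposition}\label{max_prop}
If $Q$ is strict and $F$ is $\cA$-stable, then $e^{Q(\partial)}F$ has no zeros in $T_K$.
\end{proposition}
\begin{proof}
Take $M,\delta$ from Lemma \ref{control_lemma}. By compactness, Lemma \ref{reg_lemma} applies to the family of all $e^{P_0(\partial)}F$ with $P_0 \in \cA$ and $|P_0| \leq M$. Fix a small $\epsilon$ and put $G := \cR_\epsilon F$. By Hurwitz's theorem, it suffices to show that $e^{Q(\partial)}G$ has no zeros in $T_K$.

\emph{Setup.} Fix $\kappa>0$, and take $C_0$ from Lemma \ref{reg_lemma}. We will choose $\theta>0$ small and then $R$ large. Put $M' := M+|Q|$, and define the compact convex set
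\[
\cC := \{P_0+P_1 : P_0 \in \cA,\ |P_0| \leq M,\ P_1 \text{ complex symmetric},\ |P_1| \leq 3\theta|\ee|M'\}.
\]
Let $r(x,y) := (1+|x|^2+|y|^2)^{1/2}$, whose gradient and Hessian have norm at most $1$. We consider
\[
\Phi(t,P,x,y) := \big(e^{(tQ+P)(\partial)}G\big)(z), \qquad z := x+iy+\big(\theta r(x,y)+\kappa(1+t)\big)\ee,
\]
on the compact set given by $0 \leq t \leq 1$, $P \in (1-t)\cC$, $x \in K$, $y \in \R^n$, and $r \leq R$. Note that $d(z) \geq \kappa+\theta r$ and $1+|z| \leq Cr$. We claim that $\Phi$ has no zeros.

\emph{The boundary.} For $t=0$, apply Lemma \ref{deep_lemma} to $e^{P_0(\partial)}G$ and the matrix $P_1$. This requires $C\theta r^\alpha \leq c(\kappa+\theta r)$, where $C$ does not depend on $\theta$. The inequality holds for $r$ beyond a threshold independent of $\theta$, and it holds below that threshold when $\theta$ is small. We fix such a $\theta$, small enough that also
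\[
\theta|\ee| \leq 1/2, \qquad 4\theta|\ee| \leq \delta, \qquad \theta nM' \leq \kappa.
\]
For $r=R$, apply Lemma \ref{deep_lemma} to $G$ and the bounded matrix $tQ+P$. This requires $CR^\alpha \leq c\theta R$, which holds for all large $R$. So there is $\ell>0$ such that $e^t|\Phi| > \ell$ whenever $t=0$ or $r=R$.

\emph{A first contact.} Suppose $\Phi$ has a zero. Choose a point $(t,P,x,y)$ with $e^t|\Phi| \leq \ell$ and with $t$ minimal. Then $t>0$ and $r<R$. The sets $(1-t)\cC$ grow as $t$ decreases, so by continuity $e^t|\Phi| \geq \ell$ everywhere at time $t$. Hence $e^t|\Phi| = \ell$ at our point, and $(x,y)$ is a local minimum of $\log|\Phi|$ on $K \times \R^n$.

Let $E := e^{(tQ+P)(\partial)}G$. At the corresponding point $z$, define
\[
\psi := \nabla E/E, \qquad W := \nabla^2E/E, \qquad a := \ee \cdot \psi, \qquad B := I - i\theta\,\ee\,(\nabla_y r)^T.
\]
Since $\partial z/\partial y = iB$, the chain rule gives
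\[
\nabla_x \log \Phi = \psi+\theta a\nabla_x r, \qquad \nabla_y \log \Phi = iB^T\psi, \qquad \nabla_y^2 \log \Phi = -B^T(W-\psi\psi^T)B+\theta a\nabla_y^2 r.
\]
The real part of the first expression lies in $K^*$. Pairing it with $\ee$ shows that $\re a \geq 0$. The real part of the second expression vanishes, so $\xi := B^T\psi$ is real. We have $|\xi-\psi| \leq \theta|\ee||\psi|$, and therefore
\[
\dist(\xi,K^*) \leq 2\theta|\ee||\psi| \leq 4\theta|\ee||\xi| \leq \delta|\xi|.
\]
The real part $H$ of the third expression is positive semidefinite. With $S := \xi\xi^T-H$, we obtain
\begin{equation}\label{contact}
\re(B^TWB) = S+\theta(\re a)\nabla_y^2 r.
\end{equation}

\emph{The contradiction.} Choose $P_0$ for this $S$ by Lemma \ref{control_lemma}, and put $P' := Q+B(P_0-Q)B^T$. Then $|P'-P_0| \leq 3\theta|\ee|M'$, so $P' \in \cC$. By convexity $P+sP' \in (1-t+s)\cC$, and so $(t-s,P+sP',x,y)$ lies in our compact set for small $s \geq 0$. Using (\ref{contact}), we compute
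\[
\begin{split}
\frac{d}{ds}\Big|_{s=0} \log\big(e^{t-s}|\Phi(t-s,P+sP',x,y)|\big) &= -1+\re\big((P'-Q):W\big)-\kappa\re a \\
&= -1-(Q-P_0):S+\big(\theta(P_0-Q):\nabla_y^2r-\kappa\big)\re a \\
&\leq -1.
\end{split}
\]
This contradicts the minimality of $t$, and the claim follows.

Taking $t=1$ and $R \to \infty$, we find that $e^{Q(\partial)}G$ is nonzero at $x+iy+(\theta r+2\kappa)\ee$ for all $x \in K$ and $y \in \R^n$. By the intermediate value theorem, any given point of $T_K$ has this form once $\kappa$ and then $\theta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat_thm}]
$(i) \Rightarrow (ii)$. Immediate.

$(ii) \Rightarrow (iii)$. We have $e^{P(\partial)}S(z) = S(z)+2P:S$. Now apply (\ref{quadratic}) and Lemma \ref{real_lemma}.

$(iii) \Rightarrow (i)$. First let $Q$ be strict, let $F$ be $\cA$-stable, and put $E := e^{Q(\partial)}F$. For $u \in K$ and $|a|<1$, the function $F(z+u)+aF(z-u)$ is $\cA$-stable by Lemma \ref{shift_lemma}. So Proposition \ref{max_prop} gives $E(z+u)+aE(z-u) \neq 0$ on $T_K$. Since $a$ is arbitrary, $E$ is stable. Applying this to $e^{P(\partial)}F$ for $P \in \cA$ shows that $E$ is $\cA$-stable. In general, $tQ+\epsilon\,\ee\ee^T$ is strict for $\epsilon > 0$, and we let $\epsilon \to 0$.
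\end{proof}

The basic flow of Lieb and Sokal is $e^{\partial_z \cdot \partial_w}$, which contracts a variable against a dual variable. We can now say for which cones it preserves ordinary stability.

\begin{corollary}\label{simplicial_cor}
The operator $e^{\partial_z \cdot \partial_w}$ preserves $(K \times K^*)$-stability if and only if $K$ is simplicial.
\end{corollary}
\begin{proof}
If $K$ is simplicial, then $\partial_z \cdot \partial_w$ is a sum of products of derivatives in directions of $K \times K^*$, and Theorem \ref{heat_thm} applies. Otherwise a base $\Delta \subset \R^{n-1}$ of $K$ is not a simplex. By a theorem of Leichtweiss and Palmon \cite{leichtweiss,palmon}, after an affine change of coordinates we then have $\mathbb{B} \subseteq \Delta \subseteq c+\lambda\mathbb{B}$ with $\lambda<n-1$, where $\mathbb{B}$ is the unit ball. So $K^* \subseteq L_n$, and $Xx := (x_1,(x_\perp-x_1c)/\lambda)$ maps $K$ into $L_n$. The form $S := [Xz+w,Xz+w]$ is therefore $(K \times K^*)$-Lorentzian, while $(\partial_z \cdot \partial_w) S = 2(1-(n-1)/\lambda) < 0$.
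\end{proof}

\section{Grace's Theorem}\label{grace_sect}

From here on we work with Lorentz cones. Let $\eta := \diag(1,-1,\ldots,-1)$ and $\Hyp_N := \{u \in L_N : [u,u]=1\}$. A \emph{Lorentz transformation} is a linear map which preserves $[\cdot,\cdot]$ and $L_N$. These maps act transitively on $\Hyp_N$.

\subsection{A Trace Inequality}

To an $L_N$-Lorentzian form $S$ we attach two Lorentz invariants:
\[
\tr_\eta S := \tr(\eta S), \qquad \cpc S := \inf_{u \in \Hyp_N} S(u).
\]
We use $\tr_\eta$ for non-symmetric bilinear forms as well.

\begin{lemma}\label{cap_lemma}
If $S$ is $L_N$-Lorentzian, then $\tr_\eta S \geq \cpc S \geq 0$.
\end{lemma}
\begin{proof}
Assume $S \neq 0$, and put $S_\epsilon(x) := S\big((x_1,(1-\epsilon)x_\perp)\big)$. This form is Lorentzian and positive on $L_N \setminus \{0\}$, so it attains its minimum on $\Hyp_N$ at some $u$. We have $S_\epsilon(u) \geq \cpc S$. If $[u,w]=0$, then $S_\epsilon(u,w)=0$ by minimality, and so $S_\epsilon(w) \leq 0$. Computing the trace in a Lorentz frame which starts with $u$ gives $\tr_\eta S_\epsilon \geq S_\epsilon(u)$. Now let $\epsilon \to 0$.
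\end{proof}

The next inequality is the source of the conjugate exponents. For $p=q=2$, closely related linear algebra appears in the study of entanglement-annihilating maps \cite{frz,lm}. The normal form in the proof is standard (compare \cite{loewy}).

\begin{proposition}\label{holder_prop}
Let $S$ be $(L_N \times L_{N'})$-Lorentzian, with diagonal blocks $S_1,S_2$ and off-diagonal block $S_{12}$. Suppose that
\[
\tr_\eta S_1 \leq p\cpc S_1, \qquad \tr_\eta S_2 \leq q\cpc S_2,
\]
where $p,q \geq 1$ and $1/p+1/q \geq 1$. Then $\tr_\eta(S_{12}J) \geq 0$ for every linear map $J$ with $JL_N \subseteq L_{N'}$.
\end{proposition}
\begin{proof}
We first reduce to the case where $N=N'$ and $J=I$. The hypotheses are unchanged by separate Lorentz transformations of the two factors. By continuity, we may assume that $J$ maps $L_N \setminus \{0\}$ into the interior of $L_{N'}$. Then $[Ju,Ju]$ has a minimum on $\Hyp_N$, and at the minimum $[u,w]=0$ implies $[Ju,Jw]=0$. So up to Lorentz transformations and a positive scalar, $J = \diag(1,J')$ with $|J'| \leq 1$. Pulling a Lorentzian form back along a projection which forgets transverse coordinates changes neither $\tr_\eta$ nor $\cpc$. We may therefore pad with zeros and assume $N=N'$. Then $J'$ is a convex combination of orthogonal matrices. The conclusion is linear in $J$, so we may take $J'$ orthogonal and absorb $J$ into the second factor.

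Now write $c_j := \cpc S_j$. For $a,b>0$, the form $x \mapsto S\big((ax,bx)\big)$ is $L_N$-Lorentzian. Lemma \ref{cap_lemma} and the reverse Cauchy-Schwarz inequality give
\[
a^2\tr_\eta S_1+b^2\tr_\eta S_2+2ab\tr_\eta S_{12} \geq (a\sqrt{c_1}+b\sqrt{c_2})^2.
\]
Hence $2\tr_\eta S_{12} \geq 2\sqrt{c_1c_2}-\frac{a}{b}(p-1)c_1-\frac{b}{a}(q-1)c_2$. Taking the supremum over $a/b$, we obtain
\[
\tr_\eta S_{12} \geq \sqrt{c_1c_2}\,\Big(1-\sqrt{(p-1)(q-1)}\Big) \geq 0. \qedhere
\]
\end{proof}

\subsection{The Scale of Stability Notions}

Fix $K := L_{N_1} \times \cdots \times L_{N_m}$. We call the factors \emph{sites}, we write $z = (z^1,\ldots,z^m)$ accordingly, and we put $[z,w] := \sum_j [z^j,w^j]$. The wave operator at site $j$ is $\Box_j$.

\begin{definition}\label{p_def}
Fix $p = (p_1,\ldots,p_m) \in [1,\infty)^m$. We say that $F \in \cE$ is \emph{$p$-stable} if
\[
\exp\Big(\sum_j t_j\big(p_j\partial_{u_j}^2-\Box_j\big)\Big)F
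\]
is $K$-stable for all $t_j \geq 0$ and $u_j \in \Hyp_{N_j}$. A scalar $p$ stands for $(p,\ldots,p)$.
\end{definition}

Let $\cA_p$ be the convex cone generated by the matrices $p_juu^T-\eta$ placed in the $j^\text{th}$ diagonal block, over all $j$ and all $u \in \Hyp_{N_j}$.

\begin{lemma}\label{single_lemma}
A function is $p$-stable if and only if it is $\cA_p$-stable. This condition weakens as the $p_j$ increase, and it is ordinary stability if $p_j \geq N_j$ for all $j$.
\end{lemma}
\begin{proof}
By Lemma \ref{shift_lemma}, we may ignore sums of matrices $vv^T$ with $v \in L_N$. For $\alpha \geq 2$, the matrix $Z_\alpha := e_1e_1^T+e_\alpha e_\alpha^T$ is such a sum, with $v = (e_1 \pm e_\alpha)/\sqrt2$. Since $Ne_1e_1^T-\eta = \sum_\alpha Z_\alpha$, the second sentence follows by Lorentz invariance.

For the first, consider $Y := \sum_k s_ku_ku_k^T$ with $s_k>0$ and $u_k \in \Hyp_N$, and put $t := \sum_k s_k$. After a Lorentz transformation, $\sum_k s_k[u_k,u]^2$ is minimized over $u \in \Hyp_N$ at $e_1$. Then $Y_{1\alpha}=0$ for $\alpha \geq 2$, and after a rotation $Y$ is diagonal. Since $\tr_\eta Y = t$, we get $Y = te_1e_1^T+\sum_\alpha Y_{\alpha\alpha}Z_\alpha$. So a sum of generators at one site is a single generator plus terms we may ignore.
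\end{proof}

Call a real symmetric matrix $Q$ \emph{ferromagnetic} if $QK \subseteq K$. Equivalently, each block $Q_{jk}$ maps $L_{N_k}$ into $L_{N_j}$. The matrices in $\cA_2$ are ferromagnetic, since $2e_1e_1^T-\eta = I$.

\begin{theorem}\label{flow_thm}
Let $Q$ be ferromagnetic, and suppose that $1/p_j+1/p_k \geq 1$ whenever $Q_{jk} \neq 0$. Then $e^{Q(\partial)}$ preserves $p$-stability. In particular, $F \in \cE$ is $2$-stable if and only if $e^{Q(\partial)}F$ is stable for every ferromagnetic $Q$.
\end{theorem}
\begin{proof}
We check condition $(iii)$ of Theorem \ref{heat_thm} for $\cA_p$. The forms $S$ considered there are the $K$-Lorentzian forms with $\tr_\eta S_{jj} \leq p_j\cpc S_{jj}$ for all $j$. We have
\[
Q:S = \sum_{j,k} \tr_\eta(S_{jk}J_{jk}), \qquad J_{jk} := Q_{kj}\eta,
\]
and $J_{jk}$ maps $L_{N_j}$ into $L_{N_k}$. Pull $S$ back along the map which places $x$ at site $j$, places $x'$ at site $k$, and adds the results. This gives an $(L_{N_j} \times L_{N_k})$-Lorentzian form with blocks $S_{jj}$, $S_{kk}$, $S_{jk}$, even when $j=k$. So each term of the sum is nonnegative by Proposition \ref{holder_prop}.
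\end{proof}

As in \cite{leake}, the apolarity form comes from an invariant bidifferential operator. Here it is $D := [\partial_z,\partial_w]$, and we define
\[
\langle f,g \rangle := e^D f(z)g(w)\big|_{z=w=0} = \big(f(\eta\partial)g\big)(0),
\]
with $\eta$ acting at each site. By Cauchy's estimates, the series converges absolutely when $g \in \cE$ and $|f(z)| \leq Ce^{C|z|^2}$.

\begin{theorem}\label{grace_thm}
Let $f$ be $p$-stable and let $g$ be $q$-stable, where $1/p_j+1/q_j \geq 1$ for all $j$. Then
\[
\langle f(z+\cdot),g(w+\cdot) \rangle \neq 0 \qquad \text{for all } z,w \in T_K.
\]
Further, $f(\eta\partial)g$ is $q$-stable or identically zero.
\end{theorem}
\begin{proof}
The function $f(z)g(w)$ is $(p,q)$-stable on $K \times K$. The matrix of $D$ is ferromagnetic, and it only couples each site to its copy. By Theorem \ref{flow_thm}, the function $e^Df(z)g(w) = \langle f(z+\cdot),g(w+\cdot) \rangle$ is $(p,q)$-stable. This gives the first claim, and letting $z \to 0$ gives the second.
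\end{proof}

For instance, if $N \geq 2$ and $f$ is $\frac{N}{N-1}$-stable, then $f(\eta\partial)$ preserves ordinary weak $L_N$-stability. The next two examples show that our hypotheses are needed.

\begin{example}\label{sharp_ex}
Take two sites of dimension $N \geq 3$, and fix $p,q \in [1,N]$. Put $a := \sqrt{(p-1)/(N-1)}$ and $b := \sqrt{(q-1)/(N-1)}$. By (\ref{quadratic}), the form
\[
S := (z_1+w_1)^2-\sum_{\alpha \geq 2}(az_\alpha+bw_\alpha)^2
\]
is $(p,q)$-stable. We have $(\partial_z \cdot \partial_w) S = 2-2\sqrt{(p-1)(q-1)}$, so Theorem \ref{flow_thm} fails whenever $1/p+1/q<1$.

Now take $a=b=1$ and change the signs of the $w_\alpha$ at will. We see that the flow generated by $J^1\partial_{z_1}\partial_{w_1}-\sum_{\alpha \geq 2} J^\alpha\partial_{z_\alpha}\partial_{w_\alpha}$ can preserve ordinary stability only if $J^1 \geq \sum_{\alpha \geq 2}|J^\alpha|$. This is exactly the condition of Lieb and Sokal.
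\end{example}

\begin{example}\label{fail_ex}
The polynomial $f := 1+[z,z]$ is $L_N$-stable, and
\[
e^{tD}f(z)f(w) = (1+[z,z])(1+[w,w])+4t[z,w]+2Nt^2.
\]
At $z=w=se_1$ this is a quadratic in $s^2$, whose roots are not real if $(N-2)t>2$. It then has a zero with $\re s>0$. After rescaling, this shows that Grace's theorem fails for ordinary stability for every $N \geq 3$.
\end{example}

\subsection{Gaussian Symbols}

In \cite{leake}, Grace's theorem becomes a characterization of operators by way of evaluation symbols. Here that role is played by the \emph{Gaussian symbols}
\[
\Gamma(z) := \exp\Big([z,w]+\sum_j t_j\big(2[z^j,u_j]^2-[z^j,z^j]\big)\Big), \qquad w \in T_K,\ t_j \geq 0,\ u_j \in \Hyp_{N_j}.
\]
Pairing $g$ with $\Gamma$ applies a flow of Definition \ref{p_def} with $p=2$ and then evaluates at $w$. As with the Laguerre-P{\'o}lya class, we allow Gaussian factors in the class to be preserved. Let $\cS$ consist of the functions $\Gamma(z)f(z+z_0)$, where $\Gamma$ is a Gaussian symbol, $f$ is $2$-stable, and $z_0 \in T_K$.

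Let $U$ be any set. We consider operators $T$ of the form $T\varphi(\zeta) = \langle \varphi,g_\zeta \rangle$, with $g_\zeta \in \cE$ for each $\zeta \in U$. These include all differential operators of finite order. The \emph{symbol} of $T$ is
\[
\Symb(T)(w,\zeta) := T\big[e^{[\cdot,w]}\big](\zeta) = g_\zeta(w).
\]

\begin{theorem}\label{symbol_thm}
For $T$ as above, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $T$ maps every function in $\cS$ to a function with no zeros in $U$.
\item The same holds for the functions $\Gamma(z)(e^{[z,u]}+ae^{-[z,u]})$, where $\Gamma$ is a Gaussian symbol, $u \in K$, and $|a|<1$.
\item $\Symb(T)(\cdot,\zeta)$ is $2$-stable for every $\zeta \in U$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given $\Gamma$ and $\zeta$, let $E$ be the image of $g_\zeta$ under the flow associated to $\Gamma$.

$(i) \Rightarrow (ii)$. The function $e^{[z,u]}+ae^{-[z,u]}$ satisfies (\ref{hb}) by direct computation, and it is an eigenfunction of every heat flow. So it is $2$-stable. Up to a scalar, it is also a translate by a small $z_0 \in T_K$ of another function of the same kind.

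$(ii) \Rightarrow (iii)$. The hypothesis says that $E(w+u)+aE(w-u) \neq 0$ for all $w \in T_K$, $u \in K$, and $|a|<1$. So $E$ is stable.

$(iii) \Rightarrow (i)$. The function $E$ is $2$-stable by Lemma \ref{single_lemma}. So $\langle \Gamma f(z_0+\cdot),g_\zeta \rangle = \langle f(z_0+\cdot),E(w+\cdot) \rangle$ is nonzero by Theorem \ref{grace_thm}.
\end{proof}

\section{Stability Properties of Vector Spin Systems}\label{spin_sect}

We finally turn to Problem 2. Let $\mu$ be a complex measure on $(\R^N)^m$. All measures in this section are assumed to satisfy $\int e^{|\sigma|^r}d|\mu|<\infty$ for some $r>2$, so that the Laplace transform $\widehat\mu(h) := \int e^{h \cdot \sigma}d\mu(\sigma)$ lies in $\cE$. At each site we substitute $h = (z_1,iz_\perp)$. This turns $h \cdot h$ into $[z,z]$, and it identifies $T_{L_N}$ with
\[
\Omega := \{h \in \C^N : \re h_1>|\im h_\perp|\}.
\]
We say that $\mu$ has the \emph{Lee-Yang property} if $\widehat\mu$ is stable as a function of $z$. This implies that $\widehat\mu$ has no zeros in $\Omega^m$. By Lemma \ref{real_lemma}, the converse holds when $\mu$ is real and is invariant under negating the first components of all the spins.

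A \emph{ferromagnetic interaction} is a function
\[
V(\sigma) = \sum_{j,k=1}^m \big(J^1_{jk}\,\sigma^j_1\sigma^k_1+\sigma^j_\perp \cdot J^\perp_{jk}\sigma^k_\perp\big), \qquad J^1_{jk} \geq |J^\perp_{jk}|,
\]
with real matrices $J^\perp_{jk}$. For diagonal matrices this is the condition $J^1 \geq \max_\alpha|J^\alpha|$. Multiplying $\mu$ by $\sigma_1$ applies $\partial_{z_1}$ to $\widehat\mu$, and multiplying by $\sigma_\alpha$ applies $-i\partial_{z_\alpha}$ for $\alpha \geq 2$. So $e^V$ acts as $e^{Q(\partial)}$ for a ferromagnetic matrix $Q$. Likewise $|\sigma|^2$ acts as $\Box$, and $\sigma_1^2-|\sigma_\perp|^2$ acts as $2\partial_{z_1}^2-\Box$. We obtain the following form of the Lieb-Sokal theorem.

\begin{theorem}\label{ls_thm}
If $\widehat\mu$ is $2$-stable, then $e^V\mu$ has the Lee-Yang property for every ferromagnetic interaction $V$. The hypothesis holds in each of the following cases.
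\begin{enumerate}[label=(\alph*)]
\item The measure $\exp(-\sum_j b_j|\sigma^j|^2)\mu$ has the Lee-Yang property for all $b_j \geq 0$.
\item The measure $\mu$ has the Lee-Yang property and is supported on a product of spheres centered at $0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first claim is Theorem \ref{flow_thm}. In case $(a)$, the function $\exp(-\sum_j b_j\Box_j)\widehat\mu$ is stable, so $\widehat\mu$ is even $1$-stable by Lemma \ref{shift_lemma}. Case $(b)$ is contained in case $(a)$.
\end{proof}

In general, $2$-stability involves the on-site terms $\sigma_1^2-|\sigma_\perp|^2$ together with their images under Lorentz transformations. For rotation-invariant single-spin measures those images are redundant, and we obtain the analogue of Newman's theorem.

\begin{theorem}\label{newman_thm}
Let $\mu_1,\ldots,\mu_m$ be real $\mathrm{O}(N)$-invariant measures on $\R^N$. The following are equivalent.
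\begin{enumerate}[label=(\roman*)]
\item For every ferromagnetic interaction $V$, we have $\int e^{V(\sigma)+h \cdot \sigma}\prod_j d\mu_j(\sigma^j) \neq 0$ for all $h \in \Omega^m$.
\item For every $j$ and every $b \geq 0$, we have $\int e^{b(\sigma_1^2-|\sigma_\perp|^2)+h \cdot \sigma}d\mu_j(\sigma) \neq 0$ for all $h \in \Omega$.
\end{enumerate}
\end{theorem}
\begin{proof}
$(i) \Rightarrow (ii)$. Take $V$ supported at the single site $j$, so that the integral factors.

$(ii) \Rightarrow (i)$. By Lemma \ref{real_lemma}, the function $\exp(b(2\partial_{z_1}^2-\Box))\widehat\mu_j$ is stable for all $b \geq 0$. Since $\widehat\mu_j$ is a function of $[z,z]$, it is Lorentz-invariant. We may therefore replace $\partial_{z_1}$ by $\partial_u$ for any $u \in \Hyp_N$. So each $\widehat\mu_j$ is $2$-stable, and hence so is $\prod_j\widehat\mu_j(z^j)$. Now apply Theorem \ref{ls_thm}.
\end{proof}

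For $N \leq 2$, Lemma \ref{single_lemma} shows that $b=0$ suffices in $(ii)$. We recover the theorems of Newman and of Lieb and Sokal, under our slightly stronger decay assumption.

\begin{example}
The simplest single-spin measures are those in case $(a)$ of Theorem \ref{ls_thm}. A nonzero real rotation-invariant measure has $\widehat\mu = \varphi([z,z])$, and so it has the Lee-Yang property when all zeros of $\varphi$ lie in $(-\infty,0]$. This holds for the uniform measure on a sphere, where $\varphi$ comes from a Bessel function. It also holds for $e^{-\lambda|\sigma|^4-b|\sigma|^2}d\sigma$ for all $\lambda>0$ and $b \in \R$ (\cite{km}; see also \cite{kozitsky}). These measures therefore have $1$-stable transforms, and $(i)$ holds for them for every $N$.

The exponents $1$ and $N$ are compatible in Theorem \ref{flow_thm}, which gives more. On any set of sites with no couplings inside it (including on-site terms), these measures may be replaced by \emph{arbitrary} measures with the Lee-Yang property.
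\end{example}

On spheres we can go beyond pair interactions. The next result is a vector version of the Asano contraction and of the Schur-Hadamard product of Lee-Yang polynomials \cite{asano,ruelle}. Let $d\sigma$ denote the uniform measure on $\mathbb{S} := (S^{N-1})^m$.

\begin{corollary}\label{asano_cor}
Fix a nonzero continuous function $f: \mathbb{S} \to \C$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Whenever a measure $\mu$ on $\mathbb{S}$ has the Lee-Yang property, $f\mu$ has it or is zero.
\item The measure $f\,d\sigma$ has the Lee-Yang property.
\end{enumerate}
\end{corollary}
\begin{proof}
$(i) \Rightarrow (ii)$. Take $\mu = d\sigma$.

$(ii) \Rightarrow (i)$. By Theorem \ref{ls_thm}, the measure $e^{t\sigma \cdot \tau}f(\tau)\,d\mu(\sigma)\,d\tau$ on $\mathbb{S} \times \mathbb{S}$ has the Lee-Yang property for $t \geq 0$. Let the fields acting on $\tau$ tend to $0$, and divide by $\int e^{t\sigma \cdot \tau}d\tau$, which does not depend on $\sigma$. The result is weakly stable, and it tends to $\widehat{f\mu}$ as $t \to \infty$.
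\end{proof}

\begin{remark}\label{final_rem}
For $N \geq 3$, the case $b=0$ of Theorem \ref{newman_thm}$(ii)$ is not enough for real measures. Let $\phi_\epsilon$ be the probability density proportional to $e^{-|\sigma/\epsilon|^4}$, and let $\mu_\epsilon$ have density $\phi_\epsilon+\Delta\phi_\epsilon$. Its transform is $(1+[z,z])\widehat{\phi_\epsilon}$, so it has the Lee-Yang property. As $\epsilon \to 0$, the transform tends to $1+[z,z]$ with a common bound (\ref{growth}). By Example \ref{fail_ex} and Hurwitz's theorem, two such spins with an isotropic coupling violate the Lee-Yang theorem when $\epsilon$ is small. These measures are signed. Whether a positive example exists remains open, and Theorem \ref{newman_thm} reduces that question to one about a single spin.
\end{remark}

\end{document}
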